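# Inhomogeneous approximation by primitive points: sharp criteria with moving targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For systems of $m$ linear forms in $n$ variables, $(m,n)\ne(1,1)$, we give the exact convergence–divergence criterion for inhomogeneous approximation under every Dani–Laurent–Nogueira primitivity constraint. No monotonicity is assumed, and the target may move. In the same range we prove the inhomogeneous Duffin–Schaeffer conjecture of Allen and Ramírez, including the two-dimensional moving-target conjecture of Hauke and Ramírez. For $m=n=1$, where these statements are false, we prove Khintchine's theorem with an arbitrary moving target.

## 1. Introduction

Write $\rho(q)=\varphi(q)/q$ and let $|\cdot|$ be the maximum norm. Given radii $\Psi(\mathbf q)\ge0$ and *targets* $y_{\mathbf q}\in\mathbb R^m$, a *solution* for $x\in\operatorname{Mat}_{n\times m}(\mathbb R)$ is a pair $(\mathbf p,\mathbf q)\in\mathbb Z^m\times(\mathbb Z^n\setminus\{0\})$ with
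$$|\mathbf qx-\mathbf p-y_{\mathbf q}|<\Psi(\mathbf q).$$
We call $\Psi$ *univariate* if $\Psi(\mathbf q)=\psi(|\mathbf q|)$.

Let $\pi$ be a partition of the coordinates $p_1,\dots,p_m,q_1,\dots,q_n$ into blocks of size at least two. Let $P(\pi)$ be the set of $(\mathbf p,\mathbf q)$ whose coordinates in each block have greatest common divisor $1$. Put
$$\kappa=\begin{cases}0&\text{if some block of size at least 3 contains one of the } q_j,\\ 1&\text{otherwise.}\end{cases}$$

### Previous results

*Partitions.* Dani, Laurent and Nogueira [DLN] proved a Khintchine–Groshev theorem for $P(\pi)$, for almost every fixed target, assuming monotonicity and blocks of size at least $m+1$. Allen and Ramírez [AR25] treated every fixed target and every $\pi$ when $\psi$ is non-increasing. They removed monotonicity when $mn>2$ and $\kappa=0$. For $mn>2$ they also considered targets depending on $|\mathbf q|$.

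*No constraint.* For univariate $\Psi$, monotonicity is unnecessary when $mn>2$, even with targets depending on $|\mathbf q|$ [AR23]. For $mn=2$ and a **fixed** target, it was removed by Kim [K] when $n=2$, after work of Hauke [H], and by Allen, Hauke-Treuer and Ramírez [AHR] when $m=2$. The moving-target case is [AR23, Conjecture 2].

*The constraint $\gcd(p_i,\mathbf q)=1$ for all $i$.* The homogeneous theory is complete [PV, KM, R1]. The inhomogeneous Duffin–Schaeffer theorem was proved in [AR25] for univariate $\Psi$ and $n\ge3$, and conjectured there for $n\le2$. Hauke and Ramírez [HR] proved it for $m\ge3$ and general $\Psi$, with targets depending only on $\gcd(\mathbf q)$. For $m=n=1$ it fails for moving targets [HR], and even for every fixed non-zero rational target [HMP, HL].

*Dimension one.* Szüsz [Sz] proved Khintchine's theorem for a fixed target. The moving-target version is [HR, Conjecture 2]. Michaud and Ramírez [MR] proved it under extra divergence, and for targets taking finitely many values. The recent preprint [O] on the weak inhomogeneous Duffin–Schaeffer conjecture concerns fixed targets.

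### New results

**Theorem 1.** *Let $(m,n)\ne(1,1)$, let $\pi$ be any partition as above, and let $\Psi(\mathbf q)=\psi(|\mathbf q|)$ with $\psi:\mathbb N\to[0,\infty)$ arbitrary. The targets are arbitrary, except that we assume them bounded if some block consists only of $p$-coordinates. Then almost every $x$ has infinitely many solutions in $P(\pi)$ if*
$$\sum_{q\ge1}q^{n-1}\rho(q)^{\kappa}\,\psi(q)\min\{1,\psi(q)\}^{m-1}\tag{1}$$
*diverges, and almost no $x$ does if it converges.*

For bounded $\psi$ one may replace (1) by $\sum q^{n-1}\rho(q)^\kappa\psi(q)^m$.

**Theorem 2.** *Let the targets be arbitrary. Suppose that either (a) $m\ge2$ and $\Psi$ is arbitrary, or (b) $m=1$, $n\ge2$ and $\Psi$ is univariate. Then almost every $x$ has infinitely many solutions with $\gcd(p_i,\mathbf q)=1$ for all $i$ if*
$$\sum_{\mathbf q\ne0}\big(\rho(\gcd\mathbf q)\,\Psi(\mathbf q)\big)^m$$
*diverges, and almost no $x$ does if it converges. In case (a), the statement also holds if the coprimality condition and the factor $\rho$ are both omitted.*

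**Theorem 3.** *Let $\psi:\mathbb N\to[0,\infty)$ be non-increasing with $\sum\psi(q)=\infty$, and let $(y_q)$ be any real sequence. For almost every real $x$ there are infinitely many coprime pairs $(p,q)\in\mathbb Z\times\mathbb N$ with $|qx-p-y_q|<\psi(q)$.*

Theorem 1 removes both hypotheses, $mn>2$ and $\kappa=0$, from the non-monotonic theorem of [AR25]. It also proves [AR23, Conjecture 2]. Theorem 2 proves [AR25, Conjecture 1] in every dimension except $m=n=1$, where it is false. Its case $(m,n)=(2,1)$ is [HR, Conjecture 1], and is new even for a fixed target. Theorem 2(a) also answers the question in [HR] about freely moving targets. Theorem 3 proves [HR, Conjecture 2], with coprimality added.

Two features of Theorem 1 are unavoidable.

* The factor $\rho^\kappa$ cannot be dropped. Choose distinct $q_i$ with $\rho(q_i)<2^{-i}$, put $\psi(q_i)^m=q_i^{1-n}$, and let $\psi$ vanish elsewhere. Then $\sum q^{n-1}\psi(q)^m$ diverges, but (1) converges when $\kappa=1$.
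* Some restriction on the targets is needed if a block consists only of $p$-coordinates. By the Chinese remainder theorem there are arbitrarily large cubes of vectors $\mathbf p$ on which that block is never primitive. Placing $-y_{\mathbf q}$ at the centre of such a cube of side $|\mathbf q|^2$ leaves only finitely many solutions for each $x$ when $\psi\le1$.

### Method

We delete a small proportion of the numerators to bound a second moment. This strategy goes back to Gallagher [G] and Schmidt [Sch], and is used in [AHR]. There the deleted numerators are prescribed by a coprimality condition adapted to the fixed target. Here they are chosen combinatorially. The new input is Lemma 5, which shows that for *any* targets the troublesome intersections occupy few residue classes.

Our overlap and sieve computations adapt those of [PV] and [HR]. The passage from $n=1$ to general $n$ in Theorem 2(a) follows the idea of [R2].

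## 2. The main estimate

The letter $\ell$ denotes a prime, and $\lambda$ is Lebesgue measure. Cubes are axis-parallel. Fix a unit cube $I\subset\operatorname{Mat}_{n\times m}(\mathbb R)$. Integrals are over $I$ unless stated otherwise. Implied constants may depend on $m$ and $n$.

We use Mertens' estimates, the bound $\prod_{\ell\le z}\ell\le4^z$, and the following standard facts (see [MV, Chapters 2–3], and [Sp] for (E4)).

* **(E1)** $\rho(ab)\ge\rho(a)\rho(b)$, $\ \rho(q)\gg1/\log 2q$, and $\sum_{a\le A}\rho(a)^{-C}\ll_CA$.
* **(E2)** An interval of length $L$ contains $L\rho(d)+O(d^{1/4})$ integers coprime to $d$.
* **(E3)** If $2\le M\le T\le A$, then $O(A\log M/\log T)$ integers in $[A,2A)$ have no prime factor in $(M,T]$.
* **(E4)** If $\mathbf q,\mathbf r\in\mathbb Z^n$ are linearly independent and $x$ is uniform in $I$, then $\mathbf qx$ and $\mathbf rx$ are independent and uniform modulo $\mathbb Z^m$.

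A *system* consists of a finite set $S\subset\mathbb N$, a function $\psi:S\to\{2^j:j\in\mathbb Z\}$, targets $y_{\mathbf q}$, an integer $0\le k\le m$, and the sets
$$Q_q=\{(q,q_2,\dots,q_n):1\le q_j\le q\}\qquad(q\in S).$$
If $n\ge2$, we may also impose $\gcd(q_2,q)=1$ in the definition of $Q_q$. For $\mathbf q\in Q_q$ put
$$f_{\mathbf q}(x)=\sum_{\substack{\mathbf p\in\mathbb Z^m\\ \gcd(p_i,q)=1\ (i\le k)}}\mathbf 1\big[\,|\mathbf qx-\mathbf p-y_{\mathbf q}|<\psi(q)\big].$$
Integration over the first row of $x$ gives $\int f_{\mathbf q}=\mu_q:=(2\psi(q))^m\rho(q)^k$. Set
$$F=\sum_{q\in S}\sum_{\mathbf q\in Q_q}f_{\mathbf q},\qquad W=\int F=\sum_{q\in S}\#Q_q\,\mu_q.$$

**Proposition 4.** *Suppose that one of the following holds.*

* *(I) $k=0$ and $m+n\ge3$.*
* *(II) $k=0$, $m=n=1$, and $S$ is a union of dyadic blocks $[2^t,2^{t+1})\cap\mathbb N$, on each of which $\psi$ is constant.*
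* *(III) $k=1$ and $n\ge2$.*
* *(IV) $k=m\ge2$ and $n=1$.*
* *(V) $k=n=1$, $m\ge3$, $\psi\le1$, and the targets are bounded.*
* *(VI) $k=m=n=1$, $\psi\ge1$, and the targets are bounded.*

*Then for every $\varepsilon>0$ we can write $F=F'+F''$ with $F',F''\ge0$ and*
$$\int F''\le\varepsilon W,\qquad\int (F')^2\le C_\varepsilon(W+W^2).\tag{2}$$
*The constant $C_\varepsilon$ depends only on $\varepsilon,m,n$ and, in (V) and (VI), the bound on the targets. If $n=1$, then $F'$ and $F''$ are $\mathbb Z^m$-periodic.*

We prove this in Sections 3–5 and deduce the theorems in Section 6.

## 3. An incidence lemma

Let $A,B\in\mathbb N$, $V\ge2$, $M=V^{2m+1}$ and $T\ge M$. Call an integer *rough* if it has no prime factor in $(M,T]$.

Let $y_a,y'_b\in\mathbb R^m$ be arbitrary, for integers $a\in[A,2A)$ and $b\in[B,2B)$. An *incidence* is a triple $(a,b,h)$ with $\gcd(a,b)=1$, $h\in\mathbb Z^m$ and
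$$|h+by_a-ay'_b|\le\frac1{VT}.\tag{3}$$
Note that $(a,b)$ determines $h$. The *left label* of the incidence is $(a,\ b^{-1}h\bmod a)$. Its *right label* is $(b,\ -a^{-1}h\bmod b)$.

Every coprime pair may be incident, for instance when all the vectors vanish. Nevertheless there are few labels.

**Lemma 5.** *The incidences with $b$ not rough have $O(ABV^{-1/2})$ distinct left labels. Those with $a$ not rough have $O(ABV^{-1/2})$ distinct right labels.*

*Proof.* By symmetry it suffices to prove the first statement. We begin with a counting fact.

$(*)$ *For any real $\beta$, only $O(A/V)$ integers $a\in[A,2A)$ admit an integer $e$ such that $|e-a\beta|\le2/V$ and $e/a$ has reduced denominator greater than $V$.*

Indeed, the fractions $e/a$ lie in an interval of length $4/(AV)$. Distinct fractions with reduced denominators in $(L,2L]$ are at least $1/(4L^2)$ apart, so $O(1+L^2/(AV))$ of them occur. Each arises from at most $2A/L$ values of $a$. Summing $O(A/L+L/V)$ over $L=V,2V,4V,\dots$ below $2A$ proves $(*)$.

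For each non-rough $b$, choose a factorisation $b=\sigma t$ with $t\in(M,T]$. Group the $b$ according to $\sigma$. There are at most $2B/M$ groups, and their sizes $N_\sigma$ have sum at most $B$.

Fix $\sigma$. Take incidences $(a,b,h)$ and $(a,b',h')$ with $b=\sigma t$ and $b'=\sigma t'$ in this group, and with left labels $(a,c)$ and $(a,c')$. Put $e=t'h-th'$. Eliminating $y_a$ from (3) gives
$$|e-a(t'y'_b-ty'_{b'})|\le2/V.$$
Also $e\equiv\sigma tt'(c-c')\pmod a$, and $\sigma tt'$ is a unit modulo $a$. Hence the additive order of $c_i-c'_i$ in $\mathbb Z/a\mathbb Z$ is the reduced denominator of $e_i/a$.

Call $c,c'$ *far* if one of these $m$ orders exceeds $V$. By $(*)$, a given pair $(b,b')$ produces far labels for only $O(A/V)$ values of $a$.

On the other hand, $\mathbb Z/a\mathbb Z$ has at most $V^2$ elements of order at most $V$. So each $c$ is far from all but at most $V^{2m}$ classes $c'$. Let $d_\sigma(a)$ be the number of left labels at $a$ arising from the group $\sigma$. Counting far pairs, we get
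$$\sum_a d_\sigma(a)\big(d_\sigma(a)-V^{2m}\big)_+\ll N_\sigma^2A/V.$$
By Cauchy–Schwarz, $\sum_ad_\sigma(a)\ll AV^{2m}+AN_\sigma V^{-1/2}$. Summing over $\sigma$ gives $O(AB/V+ABV^{-1/2})$. ∎

## 4. Removing resonances

### 4.1 Parallel pairs

Consider an ordered pair of parallel vectors $\mathbf q\in Q_q$, $\mathbf r\in Q_r$, possibly equal. When $n=1$, every pair is parallel. Write
$$\mathbf q=a\mathbf g,\qquad \mathbf r=b\mathbf g,\qquad\gcd(a,b)=1,\qquad\mathbf g\in\mathbb N^n.$$
Thus $q=ag$ and $r=bg$, where $g=\gcd(q,r)$.

Let $u=\psi(q)$ and $v=\psi(r)$. Let $A,B$ be the powers of two with $a\in[A,2A)$ and $b\in[B,2B)$. The *type* of the pair is $(A,B,u,v)$. Define
$$D=4\max(Bu,Av),\qquad X=\min(u/a,\,v/b),\qquad\Omega=(2X)^m\rho(g)^k.$$
Then $D$ is a power of two, and
$$D/4\le bu+av<D,\qquad XD\le8uv.\tag{4}$$

Suppose the term $\mathbf p$ of $f_{\mathbf q}$ and the term $\mathbf p'$ of $f_{\mathbf r}$ have intersecting supports. Then $h=b\mathbf p-a\mathbf p'$ satisfies
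$$|h+by_{\mathbf q}-ay_{\mathbf r}|<D.\tag{5}$$
We call any $h\in\mathbb Z^m$ satisfying (5) an *offset* of the pair. Put
$$\Phi(e)=\frac1{\rho(\gcd(g,e))},\qquad R=\frac{\rho(q)\rho(r)}{\rho(ab)}=\frac{\rho(g)^2}{\rho(\gcd(g,ab))}\le\rho(g).$$
The equality of the two expressions for $R$ is checked prime by prime.

**Lemma 6.** *The terms with offset $h$ contribute at most $(2X)^m\prod_{i\le k}\nu(h_i)$ to $\int f_{\mathbf q}f_{\mathbf r}$, where*
$$\nu(e)\le\rho(g),\qquad\nu(e)\le R\,\Phi(e)\,\mathbf 1[\gcd(e,ab)=1].$$
*In particular, each offset contributes at most $\Omega$.*

*Proof.* Fix all rows of $x$ but the first, and treat the $m$ coordinates separately. The solutions of $bp-ap'=e$ are $(p_0+at,\,p'_0+bt)$, $t\in\mathbb Z$. Replacing $t$ by $t+g$ translates both corresponding intervals by $1$. So each class $t\bmod g$ contributes at most $\min(2u/q,2v/r)=2X/g$.

Let $\nu(e)$ be the proportion of classes $t\bmod g$ with $\gcd(p,q)=\gcd(p',r)=1$. A prime dividing $e$ and $a$ divides $p$ and $q$, and similarly for $b$. Hence $\nu(e)=0$ unless $\gcd(e,ab)=1$.

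Every prime $\ell\mid g$ excludes at least one class of $t$ modulo $\ell$, and it excludes two if $\ell\nmid abe$. Therefore $\nu(e)\le\rho(g)$ and $\nu(e)\le\rho(g)^2/\rho(\gcd(g,abe))\le R\Phi(e)$. ∎

### 4.2 Resonant offsets

Let $D_0$ be a sufficiently large absolute constant. Call an offset $h$ *resonant* if either $D\le D_0$, or
$$D_0<D\le\rho(g)^{-2}\quad\text{and}\quad\rho(\gcd(g,h_1,\dots,h_m))\le\rho(g)^{3/4}.$$

Give each prime $\ell$ the weight $-\log(1-1/\ell)$. The primes dividing $g$ have total weight $\Lambda=-\log\rho(g)$. Suppose $D_0<D\le\rho(g)^{-2}$. Then $\Lambda\ge\frac12\log D$, while the primes up to $D^2$ have weight $\log\log D+O(1)<\Lambda/4$. So in this range:

$(\dagger)$ *If $d\mid g$ and $\rho(d)\le\rho(g)^{3/4}$, then the primes $\ell>D^2$ dividing $d$ have weight greater than $\Lambda/2$. In particular, any two such $d$ share a prime factor greater than $D^2$.*

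Two offsets of a pair differ by less than $2D$. Hence a pair with $D>D_0$ has at most one resonant offset, and every pair has $O(1)$.

**Lemma 7.** *In cases (I)–(V), for every $\varepsilon>0$ one can delete terms of total integral at most $\varepsilon W$ from $F$, so that resonant offsets contribute $O_\varepsilon(W)$ to the second moment of what remains. The terms deleted from $f_{\mathbf q}$ form a union of classes $\mathbf p\bmod q$.*

*Proof.* **Step 1: the cost of a deletion.** If $a\mid\mathbf q$, deleting one class $\mathbf p\bmod a$ from $f_{\mathbf q}$ removes integral at most $\mu_q\varphi(a)^{-m}$. Let $W_u$ be the part of $W$ with $\psi(q)=u$. For every $a$ and $u$,
$$\sum_{\mathbf q:\ \psi(q)=u,\ a\mid\mathbf q}\mu_q\,\varphi(a)^{-m}\ll W_u\,\varphi(a)^{-2}.\tag{6}$$
When $m+n\ge3$, this holds because at most a proportion $a^{1-n}$ of each $Q_q$ is divisible by $a$. In case (II), it holds because at most a proportion $2/a$ of each dyadic block is divisible by $a$.

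**Step 2: types needing no deletion.** Define the *depth* $s$ and the *imbalance* $\Delta$ of a type by
$$s=\min(\log_2A,\ \log_2B,\ |\log_2D|),\qquad\Delta=\max\big(|\log_2(A/B)|,\ |\log_2(u/v)|\big).$$
Given $s$, $\Delta$ and $u$, there are $O((\Delta+1)^2)$ types. Indeed, $v$ has $O(\Delta+1)$ possible values, then $s$ determines one of $A,B$ up to $O(1)$ choices, and the other has $O(\Delta+1)$ possible values. The same holds with $v$ given instead of $u$.

Since $\rho(g)\le\rho(q)/\rho(a)$, we have $\Omega\le\mu_q\varphi(a)^{-m}\min(1,av/(bu))$. A pair is determined by $(\mathbf q,a,b)$. So by (6) and (E1), the sum of $\Omega$ over one type is $O(W_u\min(B/A,v/u))$. By symmetry it is also $O(W_v\min(A/B,u/v))$. It is therefore
$$O\big((W_u+W_v)2^{-\Delta}\big).$$

Let $s_0>\log_2D_0$ be large. Call a type *deep* if $s>s_0$ and $2^\Delta\le s^4$. The resonant offsets of all other types contribute
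$$\ll W\Big(\sum_{s\le s_0}\sum_{\Delta\ge0}\frac{(\Delta+1)^2}{2^{\Delta}}+\sum_{s>s_0}\sum_{2^\Delta>s^4}\frac{(\Delta+1)^2}{2^{\Delta}}\Big)\ll s_0W.$$
We will eliminate the resonant offsets of deep types entirely.

**Step 3: few labels.** Fix a deep type and put
$$V=s^{25},\qquad M=V^{2m+1},\qquad T=2^s/V.$$
For large $s_0$ we have $M\le T\le\min(A,B)$.

Fix also $\mathbf g$. Let $\mathcal R$ be the set of triples $(a,b,h)$ such that $(a\mathbf g,b\mathbf g)$ is a pair of this type, $\gcd(a,b)=1$, and $h$ is a resonant offset. Either $D\le2^{-s}$ or $D\ge2^s$, and in both cases $(a,b)$ determines $h$.

Define labels as in Section 3. Terms with offset $h$ satisfy $\mathbf p\equiv b^{-1}h\pmod a$ and $\mathbf p'\equiv-a^{-1}h\pmod b$. So a triple is eliminated by deleting its left label from $f_{a\mathbf g}$, or its right label from $f_{b\mathbf g}$.

*Claim.* The triples in $\mathcal R$ with $a,b$ not both rough split into two families. The first has $O(ABs^{-12})$ distinct left labels, and the second has $O(ABs^{-12})$ distinct right labels.

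If $D\le2^{-s}$, this follows from (5) and Lemma 5, with $y_a=y_{a\mathbf g}$ and $y'_b=y_{b\mathbf g}$.

Suppose $D\ge2^s$. By $(\dagger)$ and weighted averaging over the primes dividing $g$, for any subset of $\mathcal R$ some prime $\ell>D^2$ divides $h$ for at least half of its triples. Iterating, we find $O(\log V)$ such primes that cover all but $AB/V$ triples. Put the uncovered triples in the first family.

For a chosen prime $\ell$, divide (5) by $\ell$. Since $D/\ell<2^{-s}$, the triples $(a,b,h/\ell)$ with $\ell\mid h$ are incidences for the vectors $y_{a\mathbf g}/\ell$ and $y_{b\mathbf g}/\ell$. Multiplying their residue classes by $\ell$ gives the labels of $(a,b,h)$. Lemma 5 therefore gives $O(ABV^{-1/2}\log V)$ labels in total. This proves the claim.

**Step 4: deletion.** In the first family, call $a$ *heavy* if it carries more than $Bs^{-6}$ left labels. There are $O(As^{-6})$ heavy $a$. For each triple of this family, delete its left label if $a$ is not heavy, and its right label otherwise. Treat the second family symmetrically.

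This deletes $O(Bs^{-6})$ classes at each $a$ and $O(As^{-6})$ classes at each $b$. Summing over all $\mathbf g$ by (6), the cost is
$$\ll s^{-6}\big(W_uB/A+W_vA/B\big)\le(W_u+W_v)s^{-2}.$$

It remains to treat triples with $a$ and $b$ both rough. By symmetry suppose $A\ge B$, and delete all their left labels. Put $\eta=(\log s)/s$. By (E3), this deletes $O(\eta B)$ classes at each of $O(\eta A)$ values of $a$. By (6), Hölder's inequality and (E1), the cost over all $\mathbf g$ is
$$\ll W_u\,\eta B\sum_{\substack{A\le a<2A\\ a\text{ rough}}}\varphi(a)^{-2}\ll W_u\,\eta^{7/4}\,\frac BA\ll W_us^{-3/2}.$$

There are $O((\log s)^3)$ deep types with given $s$ and given $u$, or given $v$. So the total cost is $O\big(W\sum_{s>s_0}(\log s)^3s^{-3/2}\big)$. This is at most $\varepsilon W$ when $s_0=s_0(\varepsilon,m,n)$ is large. ∎

## 5. Proof of Proposition 4

In cases (I)–(V), let $F''$ be the sum of the terms deleted in Lemma 7. It suffices to show that non-parallel pairs and non-resonant offsets contribute $O(W+W^2)$ to $\int F^2$.

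Non-resonant offsets occur only when $D>D_0$. Such a pair has $O(D^m)$ offsets, so Lemma 6 and (4) give
$$\int f_{\mathbf q}f_{\mathbf r}\ll\Omega D^m\ll(uv)^m.\tag{7}$$
For a non-parallel pair we also write $u=\psi(q)$, $v=\psi(r)$. Dropping coprimality and using (E4) gives $\int f_{\mathbf q}f_{\mathbf r}\le(4uv)^m$. These two bounds settle **cases (I) and (II)**.

### Case (III)

Assume $r\le q$ and put $E=\max_j|q_j-qr_j/r|$.

Given $\mathbf r$ and $q$, only $O(q^{(n-1)/2})$ vectors $\mathbf q\in Q_q$ have $E<q^{1/2}$, and these include any vector parallel to $\mathbf r$. Apart from resonant offsets, each contributes $O((uv)^m)$. By (E1), $q^{(n-1)/2}(uv)^m\ll\#Q_q\,\mu_q\mu_r$. So these pairs contribute $O(W^2)$.

Now suppose $E\ge q^{1/2}$. The integral factors over the columns of $x$. By (E4), each column after the first gives $4uv$.

For the first column $(x_1,\dots,x_n)$, replace $x_1$ by $\xi=x_1+\sum_{j\ge2}r_jx_j/r$. By periodicity in $x_1$, we may take $\xi\in[0,1]$. The two linear forms become
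$$r\xi\qquad\text{and}\qquad q\xi+\sum_{j\ge2}(q_j-qr_j/r)x_j.$$
Integrate first over an $x_j$ whose coefficient has modulus $E$. By (E2) this gives $O(u\rho(q))$. Integration over $\xi$ then gives $2v\rho(r)$. Hence $\int f_{\mathbf q}f_{\mathbf r}\ll\mu_q\mu_r$, which completes this case.

### Two estimates for $n=1$

Let $D>D_0$. By symmetry assume $v\le u$, and put $K=\max(a,b)$.

Let $J$ be the set of integers coprime to $ab$ that (5) allows as a given coordinate of an offset. It lies in an open interval of length $2D$. Put
$$z=\tfrac14\log D,\qquad w=\prod_{\ell\mid ab,\ \ell\le z}\ell,\qquad\Gamma=\prod_{\ell\mid ab,\ \ell>z}\Big(1-\frac1\ell\Big)^{-1},$$
$$Y=RD\rho(w)=D\rho(q)\rho(r)\Gamma.$$
Then $w\le4^z\le D^{1/2}$ and $\rho(w)\gg1/\log D$.

Factor $\Phi=\Phi_0\Phi_1$, where $\Phi_0$ comes from the primes up to $2D$ and $\Phi_1$ from the larger primes. Let $\Pi$ be the product of the primes up to $2D$. Then $\Phi_0(e)\le\sum_{d\mid\gcd(e,\Pi)}1/\varphi(d)$. At most $2D\rho(w)/d+w$ elements of $J$ are divisible by $d$. Hence
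$$R\sum_{e\in J}\Phi_0(e)\ll R\big(D\rho(w)+w\log D\big)\ll Y.\tag{8}$$
The corresponding main term $\mathcal M=X^mD^{m-k}Y^k$ satisfies
$$\mathcal M\ll\mu_q\mu_r\Gamma^k,\qquad\mathcal M\le\Omega D^m.\tag{9}$$

**Lemma 8.** *Let $n=1$ and $m\ge2$. Fix $q$ and a power of two $D>D_0$. Let $\sum'$ run over those $r$ with $v\le u$ that give this value of $D$. Then, with $\Gamma_0=\exp(8m+8)$ and any fixed $C\ge0$,*
$$\sum\nolimits'\Omega\,\rho(ab)^{-C}\ll_C\mu_q,\qquad\sum\nolimits'\Omega\,\mathbf 1[\Gamma>\Gamma_0]\ll\mu_qD^{-m-1}.$$
*Consequently, the sum of $\mathcal M$ over all pairs with $D>D_0$ is $O(W+W^2)$.*

*Proof.* Since $X\le u/K$, we have
$$\Omega\le\mu_q\rho(a)^{-m}K^{-m}.\tag{10}$$
The pair $(a,b)$ determines $r$. Put $H=D/u$. By (4), $b<H$ and $K\ge H/8$.

For $t\ge0$, the pairs with $K\in[2^{t-3}H,2^{t-2}H)$ lie in the rectangle $[1,2^tH]\times[1,H]$, and they satisfy $K^{-m}\le K^{-2}\ll4^{-t}H^{-2}$. By (E1), every fixed power of $1/\rho(ab)$ has bounded mean on such a rectangle. Summing over $t$ gives the first bound.

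For $\ell>z$ we have $(1-1/\ell)^{-z}=1+O(z/\ell)$. Expanding as a divisor sum gives
$$\sum_{a\le L}\ \prod_{\ell\mid a,\ \ell>z}(1-1/\ell)^{-z}\le L\prod_{\ell>z}\big(1+O(z/\ell^2)\big)\ll L.$$
So $\Gamma^z$ also has bounded mean on these rectangles. By Cauchy–Schwarz, so does $\rho(a)^{-m}\Gamma^{z/2}$. The second bound follows because
$$\mathbf 1[\Gamma>\Gamma_0]\le(\Gamma/\Gamma_0)^{z/2}=\Gamma^{z/2}D^{-m-1}.$$

For the last assertion, use the first bound in (9) when $\Gamma\le\Gamma_0$ and the second otherwise. Then sum over $q$ and $D$. ∎

### Case (IV)

We have $\Phi-\Phi_0\le\Phi\log\Phi_1$. A prime exceeding $2D$ divides at most one element of $J$, so $\sum_{e\in J}\log\Phi_1(e)\le\Lambda$. With (8), this gives, for every non-empty $J'\subset J$,
$$\sum_{e\in J'}\nu(e)\ll Y+R\Lambda\max_{e\in J'}\Phi(e).\tag{11}$$

If $D>\rho(g)^{-2}$, the last term is at most $RD^{1/2}\log D\ll Y$. The pair then contributes $O(\mathcal M)$.

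Suppose $D\le\rho(g)^{-2}$. Put $\theta=1/(4m)$ and $Z=\rho(g)/\rho(ab)$, so that $R\le\rho(g)Z$. Call $e\in J$ *special* if $\rho(\gcd(g,e))\le\rho(g)^{1-\theta}$.

By $(\dagger)$, at most one $e\in J$ is special, and it has $\nu(e)\le\rho(g)\le Z$. By (11), the other elements have total
$$\sum\nu(e)\ll Y+Z\Lambda\rho(g)^{\theta}\ll Y+Z\rho(g)^{\theta/2}\le Y+ZD^{-\theta/4}.$$

If all coordinates of $h$ are special, then the primes dividing $g$ but not $\gcd(h_1,\dots,h_m)$ have weight at most $m\theta\Lambda=\Lambda/4$. Such an $h$ is resonant. So the non-resonant offsets contribute
$$\ll X^m(Y+ZD^{-\theta/4})(Y+Z)^{m-1}.\tag{12}$$
If $Y\ge Z$, this is $O(\mathcal M)$.

If $Y<Z$, put $\zeta=D\rho(q)$. Then $Y/Z=\zeta\rho(w)\rho(r)/\rho(g)$, so
$$\zeta\rho(ab)^2\le Y/Z\le\zeta.$$
In particular $Y/Z<1<\zeta^{-1}\rho(ab)^{-2}$. Hence $Y/Z\le\rho(ab)^{-2}\min(\zeta,\zeta^{-1})$, and (12) is
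$$\ll\Omega\,\rho(ab)^{-m-2}\big(\min(\zeta,\zeta^{-1})+D^{-\theta/4}\big).$$
For fixed $q$, the bracket depends only on $D$ and has bounded sum over the powers of two $D>D_0$. By Lemma 8, these terms total $O(W)$ and the terms $\mathcal M$ total $O(W+W^2)$.

### Case (V)

Here $D_0<D\le4K$, so $ab>1$ and $0\notin J$. Since the targets are bounded, $|e|\ll K$ on $J$.

If $K\le D^{2m}$, each $e\in J$ has $O(1)$ prime factors exceeding $2D$. Thus $\Phi_1(e)\ll1$, and by (8) the pair contributes $O(\mathcal M)$. Lemma 8 handles these pairs.

If $K>D^{2m}$, then by (7) and (10) the pair contributes $O(\mu_q\rho(a)^{-m}K^{-5/2})$. By (E1), the sum of this over all $a,b$ is $O(\mu_q)$.

### Case (VI)

Take $F''=0$. Since $u,v\ge1$, (4) gives $D>K$. For each $q$ there are therefore $O(1)$ pairs with $D\le D_0$, and each contributes $O(\mu_q)$.

Let $D>D_0$. Then $|e|\ll D$ on $J$, so $\Phi_1(e)\ll1$ for $e\ne0$. Also $ab\le D^2$ has $O(\log D)$ prime factors, so $\Gamma\ll1$. By (8) and (9), the non-zero offsets contribute $O(\mu_q\mu_r)$. The offset $0$ contributes only when $a=b=1$, and then at most $\mu_q$.

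This completes the proof of Proposition 4. ∎

## 6. Proofs of the theorems

### Two lemmas

**Lemma 9.** *Let $0\le F_N^*\le F_N$ be measurable on $I$, and let $W_N\to\infty$. Suppose that for each $\varepsilon>0$, every $F_N$ has a decomposition satisfying (2) with $W=W_N$ and with $C_\varepsilon$ independent of $N$. Suppose also that, for some $c>0$ and every cube $U\subset I$,*
$$\liminf_{N\to\infty}W_N^{-1}\int_UF_N^*\ge c\lambda(U).\tag{13}$$
*Then $\sup_NF_N^*=\infty$ almost everywhere on $I$.*

*Proof.* Assume $W_N\ge1$ and put $G_N=F_N^*/W_N$. By (2), $\int_EG_N\le\varepsilon+(2C_\varepsilon\lambda(E))^{1/2}$ for measurable $E\subset I$. So the $G_N$ are uniformly integrable.

Let $E=\{\sup_NF_N^*<\infty\}$ and suppose $\lambda(E)>0$. On $E$ we have $G_N\to0$, so $\int_EG_N\to0$ by Vitali's theorem.

Choose a finite union $U$ of essentially disjoint cubes with $\lambda(U)\ge\lambda(E)/2$, and with $\lambda(U\setminus E)$ so small that $\int_{U\setminus E}G_N\le c\lambda(E)/4$ for all $N$. Then $\limsup\int_UG_N\le c\lambda(E)/4$, contradicting (13). ∎

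**Lemma 10.** *Let $U$ be a cube of side $\gamma$, let $|\mathbf q|=q$, and put $L=\gamma q/2$. Suppose that $\mathcal P\subset\mathbb Z^m$ has at least $\delta L^m$ points in every cube of side $L$ contained in $\mathbf qU-y_{\mathbf q}$. If $0\le\psi_1,\dots,\psi_m\le L/2$, then*
$$\int_U\#\{\mathbf p\in\mathcal P:\ |(\mathbf qx-\mathbf p-y_{\mathbf q})_i|<\psi_i\text{ for all }i\}\,dx\ \ge\ \delta\,\psi_1\cdots\psi_m\,\lambda(U).$$

*Proof.* Choose $j$ with $|q_j|=q$ and fix all rows of $x$ except the $j$th. Then $\mathbf qx-y_{\mathbf q}$ runs over a cube of side $2L$. Each point of $\mathcal P$ in the concentric cube of side $L$ contributes $\prod_i(2\psi_i/q)$. Now integrate over the other rows. ∎

In each divergence proof below, we round the positive radii down to powers of two and discard the zero radii. This preserves divergence. The function $F_N^*$ counts solutions of the required kind with $|\mathbf q|\le N$. Since $I$ is arbitrary, it suffices to verify the hypotheses of Lemma 9.

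### Proof of Theorem 1

*Convergence.* For given $\mathbf q$ with $|\mathbf q|=q$, the set of $x\in I$ having a solution has measure at most $\min(1,2\psi(q))^m$. By Borel–Cantelli, this suffices when $\kappa=0$.

If $\kappa=1$, choose $j$ with $|q_j|=q$. Its block has two elements. If the other element is a $q$-coordinate, only $O(q^{n-1}\rho(q))$ such vectors $\mathbf q$ are allowed. If it is a $p$-coordinate, integration over row $j$ bounds the measure by $2\psi(q)\rho(q)\min(1,2\psi(q))^{m-1}$. Borel–Cantelli applies again.

*Divergence.* After relabelling coordinates, the block containing $q_1$ falls into one of three cases.

* $\kappa=0$ and the block has size at least three. Take $k=0$.
* $\kappa=1$ and the block is $\{q_1,q_2\}$. Take $k=0$ and impose $\gcd(q_2,q)=1$ in $Q_q$.
* $\kappa=1$ and the block is $\{q_1,p_1\}$. Take $k=1$.

In each case $\#Q_q\,\mu_q=2^mq^{n-1}\rho(q)^\kappa\psi(q)^m$.

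If $k=n=1$, then $p_2,\dots,p_m$ form blocks among themselves. Since $m\ge2$, it follows that $m\ge3$ and that the targets are bounded.

First suppose that (1) still diverges when $\psi$ is replaced by $\min(1,\psi)$, and make this replacement. Let $F_N$ come from the system with $q\le N$. It falls under case (I), (III) or (V). Let $f^*_{\mathbf q}\le f_{\mathbf q}$ count the solutions in $P(\pi)$. To obtain (13), it is enough to prove
$$\sum_{\mathbf q\in Q_q}\int_Uf^*_{\mathbf q}\gg\lambda(U)\,\#Q_q\,\mu_q\tag{14}$$
for all sufficiently large $q$, with an implied constant independent of $U$.

We use Lemma 10. A block $\{q_1,q_2\}$ is automatically primitive. A block $\{q_1,p_1\}$ admits at least $L\rho(q)/2$ values of $p_1$ in each interval of length $L$, by (E2).

Every other block contains two coordinates different from $q_1$. Choose two such coordinates and impose one of the following conditions, each of which makes the block primitive. Recall that $\sum_\ell\ell^{-2}<0.46$.

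1. For $q_j,q_{j'}$, require $\gcd(q_j,q_{j'})=1$. At least half of the pairs in $[1,q]^2$ qualify.
2. For $p_i,q_j$, require $\gcd(p_i,q_j)=1$. By (E2), at least $L\rho(q_j)/2$ values of $p_i$ qualify. The mean of $\rho(q_j)$ on $[1,q]$ is at least $1-\sum_\ell\ell^{-2}>1/2$.
3. For $p_i,p_{i'}$, require that no prime $\ell\le Hq$ divide both, where $H\ge2$ is a constant. In a square of side $L$ this excludes at most
$$\sum_{\ell\le Hq}(L/\ell+1)^2\le(0.46+o(1))L^2$$
pairs. The condition suffices if the block contains a $q$-coordinate, since that coordinate lies in $[1,q]$. Otherwise the targets are bounded, and it suffices once $H$ is chosen so that $\mathbf qU-y_{\mathbf q}\subset[-Hq,Hq]^m$.

These conditions involve disjoint sets of coordinates, so the proportions multiply. Applying Lemma 10 and summing over $Q_q$ gives (14).

It remains to treat the case where (1) diverges for $\psi$ but converges for $\min(1,\psi)$. Then $\psi(q)>1$ infinitely often. This forces $n=\kappa=1$, since otherwise $q^{n-1}\rho(q)^\kappa\gg1$. Thus $\sum_{\psi(q)>1}\rho(q)\psi(q)=\infty$.

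Keep only these $q$, and replace $\psi$ by $\min(\psi,1/\rho)$. The sum still diverges, and $1\le\psi(q)\ll\log2q$. Let $f_q^*$ count the solutions in $P(\pi)$ with error less than $\psi(q)$ in the first coordinate and less than $1/2$ in the others.

Then $f_q^*(x)\le f_q(x_1)$, where $f_q$ belongs to a one-dimensional system of case (VI). The count above gives $\int_Uf_q^*\gg\lambda(U)\rho(q)\psi(q)$ for large $q$. So Lemma 9 applies again. ∎

### Proof of Theorem 2

Write $\mathbf q=d\mathbf v$, with $d=\gcd\mathbf q$ and $\mathbf v$ primitive. The number of admissible solutions with this $\mathbf q$ is a periodic function of $\mathbf vx$, with integral $(2\rho(d)\Psi(\mathbf q))^m$. The convergence statement follows from Borel–Cantelli.

*Divergence in case (a).* Replace $\Psi(\mathbf q)$ by $\min(\Psi(\mathbf q),1/\rho(d))$, which preserves divergence. Split the vectors according to the sign of their first non-zero coordinate, and keep a half on which the series diverges. Distinct primitive vectors in this half are linearly independent.

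The number of admissible solutions with $|\mathbf q|\le N$ is
$$F_N(x)=\sum_{\mathbf v}F_{\mathbf v}(\mathbf vx).$$
Here $F_{\mathbf v}$ comes from the system of case (IV) with radii $\Psi(d\mathbf v)$ and targets $y_{d\mathbf v}$, for $d\le N/|\mathbf v|$. Write $W_{\mathbf v}$ for its integral and $W_N=\sum_{\mathbf v}W_{\mathbf v}$.

Apply Proposition 4 to each $F_{\mathbf v}$. The deleted parts have total integral at most $\varepsilon W_N$. By periodicity and (E4),
$$\int\Big(\sum_{\mathbf v}F'_{\mathbf v}(\mathbf vx)\Big)^2\le W_N^2+C_\varepsilon\sum_{\mathbf v}(W_{\mathbf v}+W_{\mathbf v}^2)\le(C_\varepsilon+1)(W_N+W_N^2).$$
By (E2), Lemma 10 applies for large $|\mathbf q|$ with $\delta=(\rho(d)/2)^m$. This gives (13) with $F_N^*=F_N$.

For the version without coprimality, replace $\rho$ by $1$ and use case (I) in place of (IV).

*Divergence in case (b).* The hypothesis implies $\sum q^{n-1}\min(1,\psi(q))=\infty$, so we may assume $\psi\le1$. Use case (I) with unrestricted $Q_q$. The condition $\gcd(p,q_2)=1$ implies $\gcd(p,\mathbf q)=1$. So (14) follows as in item 2 above. ∎

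### Proof of Theorem 3

On $[2^t,2^{t+1})$, replace $\psi$ by $\min(1,\psi(2^{t+1}))$. This does not increase $\psi$, and it preserves divergence by Cauchy condensation.

For $N$ of the form $2^t-1$, the system with $k=0$ and $q\le N$ falls under case (II). Let $f_q^*$ count the solutions with $\gcd(p,q)=1$. By (E2) and Lemma 10,
$$\int_Uf_q^*\ge\tfrac12\rho(q)\psi(q)\lambda(U)$$
for large $q$. By (E1) and Cauchy–Schwarz, the mean of $\rho$ on each dyadic block is $\gg1$. Since $\psi$ is constant on these blocks, (13) holds. Lemma 9 completes the proof. ∎
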